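\documentclass[10pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\mer}{\mathfrak{m}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\FP}{\textup{(F)}}

\title{Existence of Reeb chords with distinct endpoints in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
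\begin{document}
\maketitle

\begin{abstract}
The strong form of Arnold's chord conjecture asks whether a Legendrian knot
in the three-sphere has a Reeb chord with distinct endpoints. The answer is
known to be yes for uniformly convex hypersurfaces, and no for certain toric
ones. We determine how the conjecture can fail. For any contact form on
$S^3$, a Legendrian knot without such a chord consists of periodic points
with a common period. In particular, the conjecture holds for every
non-degenerate contact form on $S^3$. On an arbitrary closed contact
three-manifold, we show that a Legendrian knot has infinitely many chords
with distinct endpoints apart from three exceptional cases, all of which
occur. Following an idea of Shibata, we move the point constraints of
holomorphic curves onto a periodic orbit and compare the result with the
Weyl law. This reduces the problem to one about area-preserving surface maps.
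\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Throughout, $Y$ is a closed connected three-manifold and $\lambda$ is a
smooth contact form on it. We denote the Reeb vector field by $R$ and its
flow by $\phi^t$. The form is non-degenerate if $1$ is never an eigenvalue
of the linearized return map of a periodic orbit, simple or not.
A knot $\Lambda\subset Y$ is Legendrian if $\lambda|_\Lambda=0$.
A Reeb chord of $\Lambda$ is a trajectory $[0,T]\to Y$ of $R$, with $T>0$,
whose endpoints lie on $\Lambda$. The endpoints may coincide. In that case
the chord is just a periodic orbit passing through $\Lambda$.

Arnold \cite{A} conjectured that every Legendrian knot in the standard
contact three-sphere has a chord for every contact form.
Mohnke \cite{M} proved this, and Hutchings and Taubes \cite{HT1,HT2}
extended it to all closed contact three-manifolds. These theorems allow the
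chord to be a periodic orbit. The \emph{strong chord conjecture} is the
statement on the sphere with the requirement that the endpoints be distinct.

The known positive results on the strong conjecture in the sphere assume
some form of convexity. Kang \cite{K} proved it for strictly convex
hypersurfaces whose shortest periodic orbits are Morse--Bott.
Kang and Zhang \cite{KZ} treated a class of toric domains. Cant \cite{C}
proved it for all uniformly convex hypersurfaces in $\R^4$, by finding a
chord shorter than every periodic orbit. On the other hand, there is a toric
counterexample. It appears in \cite{K}, and we understand that it goes back
to Hutchings. We recall it in Example~\ref{ex:sharp}(a). In this example the
knot lies on a torus filled by periodic orbits.

We next recall what is known about the number of chords.
Colin, Hryniewicz and Rechtman \cite[Theorem 1.10]{CHR} considered Reeb flows
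with a $\partial$-strong Birkhoff section. They showed that a Legendrian knot
has infinitely many geometrically distinct chords, unless the flow has exactly
two simple periodic orbits. Their count includes periodic orbits, so it does
not give a chord with distinct endpoints. They obtain many chords that are not
on periodic orbits when the flow is generic and the knot may be perturbed
\cite[Corollary 1.13]{CHR}.

We assume neither convexity nor genericity, and we do not perturb the knot.
Our main result says that every counterexample to the strong conjecture
consists of periodic points, as the toric one does.

\begin{theorem}\label{thm:main}
Suppose that $H_1(Y;\Z/2\Z)=0$; for example, $Y=S^3$. Let $\lambda$ be any
contact form on $Y$. If a Legendrian knot $\Lambda$ has no Reeb chord with
distinct endpoints, then there is $T>0$ such that $\phi^T(u)=u$ for all
$u\in\Lambda$.
\end{theorem}

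A periodic orbit meets $\Lambda$ in a finite set, because $R$ is nowhere
tangent to $\Lambda$. So the conclusion forces uncountably many periodic
orbits.

\begin{corollary}\label{cor:nondeg}
The strong chord conjecture holds for every contact form on $S^3$ with at
most countably many simple periodic orbits. In particular, it holds for
every non-degenerate contact form on $S^3$.
\end{corollary}

We do not decide which degenerate forms carry a knot as in
Theorem~\ref{thm:main}. For uniformly convex hypersurfaces this is excluded
by \cite{C}, and we do not reprove that result.

Most of the paper is devoted to the following theorem. It applies to all
three-manifolds and also gives multiplicity.

\begin{theorem}\label{thm:general}
Let $\Lambda$ be a Legendrian knot in $(Y,\lambda)$. Suppose that only
finitely many pairs of distinct points of $\Lambda$ are joined by a Reeb
chord. Then one of the following holds.
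\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $T>0$ such that $\phi^T(u)=u$ for all $u\in\Lambda$.
\item There are exactly two simple periodic orbits. The knot $\Lambda$ meets
both, and every chord runs along one of them.
\item The knot $\Lambda$ meets infinitely many periodic orbits, and some
class in $H^1(Y;\Z)$ takes the value $1$ on $\Lambda$.
\end{enumerate}
\end{theorem}

For instance, suppose that $\lambda$ is non-degenerate and has at least three
simple periodic orbits. Then every rationally null-homologous Legendrian
knot has infinitely many chords with distinct endpoints.

\begin{example}\label{ex:sharp}
Each case occurs for a knot with no chord with distinct endpoints.
\begin{enumerate}[label=(\alph*)]
\item On the boundary of a star-shaped toric domain in $\R^4$, write
$\lambda=x_1d\vartheta_1+x_2d\vartheta_2$ with $\vartheta_i\in\R/\Z$.
Suppose that the moment curve passes through $(1,1)$ with vertical tangent.
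On the torus over this point, $R=\partial_{\vartheta_1}$. The Legendrian knot
$\{\vartheta_1+\vartheta_2=0\}$ meets each orbit of this torus once.
\item Intersect an irrational ellipsoid in $\mathbb C^2$ with $\R^2$ and
divide by $\pm1$. The resulting knot in $\R P^3$ meets each of the two
periodic orbits once, and meets every other trajectory at most once.
\item Take a fibre of the unit cotangent bundle of a flat two-torus.
Every geodesic loop on a flat torus is a closed geodesic.
\end{enumerate}
\end{example}

The last example has no analogue on other surfaces.

\begin{corollary}\label{cor:finsler}
Let $q$ be a point of a closed connected Finsler surface other than the
torus. Suppose that only finitely many geodesic loops at $q$, counted by their
initial and final velocities, have a corner at $q$. Then either all geodesics
through $q$ are closed with a common period, or there are exactly two prime
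closed geodesics.
\end{corollary}

\subsection{Idea of the proof and organization}

The starting point comes from Shibata's work on positive hyperbolic orbits
\cite{S}. He lets the base point of the $U$-map converge to a periodic orbit,
and uses the limit curve to control trivial cylinders \cite[Lemma 5.1]{S}.
This leads to a bound $k\le CL$ for the number $k$ of $U$-steps below action
$L$. The bound contradicts the Weyl law, by which $k$ grows like $L^2$.

We apply this idea to $k$ point constraints at once. We let all of them
converge to one point of a periodic orbit, along a transverse holomorphic
disk. If the limit were only a trivial cylinder near this point, its
multiplicity would be at least $k$. This again gives $k\le CL$.
Hence a nontrivial curve of uniformly bounded action passes through every
point. From these curves we build a fibration transverse to the flow, in the
complement of finitely many periodic orbits. Such Birkhoff sections were
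constructed under genericity assumptions in \cite{CM,CDHR}, building on
\cite{CDR}. Theorem~\ref{thm:main} concerns degenerate forms as well, so we
give a complete proof of what we need.

We then project $\Lambda$ along the flow to a fibre $P$. Suppose that there
is no chord with distinct endpoints. Then the projected curve can meet its
images under the return map only at periodic points, and only with the same
parameter on both curves. Two consecutive intersection points determine a
simple closed curve, which we call a lobe. We prove that every lobe contains,
in its parameter interval, a lobe that is essential in $P$. We also prove that
infinitely many disjoint essential lobes yield a map $Y\to S^1$ of degree one
on $\Lambda$. So outside case (c) there are few lobes, and this forces
(a) or (b).

Section~\ref{sec:prelim} collects the known results that we use.
Sections~\ref{sec:curves} and \ref{sec:fibration} construct the curves and the
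fibration. Section~\ref{sec:gaps} treats arcs of $\Lambda$ without periodic
points; there we use ideas from \cite{CHR}. Section~\ref{sec:lobes} studies
lobes. The main results are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Blow-ups and invariant measures}

A periodic link is a finite union $L$ of simple periodic orbits.
Let $M_L$ be obtained from $Y$ by replacing each point of $L$ with its circle
of normal rays. This is a compact manifold with interior $Y\setminus L$ and
one boundary torus for each orbit $\gamma\subset L$. The flow lifts to a
smooth flow on $M_L$, which on the boundary is induced by the linearized flow;
see \cite{Hr}.

Choose a longitude $l$ of $\gamma$, and let $\mer$ be the positive meridian.
Let $\theta$ be the rotation number of the linearized flow with respect to
$l$. Every invariant measure on the torus over $\gamma$ has asymptotic cycle
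proportional to $l+\theta\mer$.

Let $y\in H^1(Y\setminus L;\R)$, and let $\mu$ be a finite invariant measure
on $Y$. Choose a closed form $\eta$ on $M_L$ in the class $y$ and an invariant
lift $\tilde\mu$ of $\mu$ to $M_L$. Put
\[
 y(\mu)=\int_{M_L}\eta(R)\,d\tilde\mu .
\]
By the previous paragraph, this does not depend on the choices. It is
unchanged if we enlarge $L$. It is weakly continuous in $\mu$, since a limit
of lifts is a lift of the limit.

We regard a simple periodic orbit $\gamma$ as an invariant measure whose mass
is its period. If $\gamma\not\subset L$, then $y(\gamma)$ is the usual pairing.
If $\gamma\subset L$, then
\begin{equation}\label{eq:binding}
 y(\gamma)=y(l)+\theta\,y(\mer).
\end{equation}

\subsection{Holomorphic curves}

An almost complex structure $J$ on $\R_s\times Y$ is $\lambda$-compatible if
it is $\R$-invariant, sends $\partial_s$ to $R$, and restricts to a
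$d\lambda$-compatible complex structure on $\ker\lambda$.
The product of $\R$ with a trajectory is $J$-holomorphic. We call it a leaf.
A leaf over a periodic orbit is a trivial cylinder.

For non-degenerate $\lambda$, we consider $J$-holomorphic curves and currents
with finitely many ends, all asymptotic to periodic orbits, as in \cite{H1}.
The \emph{action} of such a current is the total period of its positive ends.
If the action is at most $A$, then Stokes' theorem gives
\begin{equation}\label{eq:area}
 \int_{\Ccal}d\lambda\le A,\qquad
 \area\bigl(\Ccal\cap([s,s+r]\times Y)\bigr)\le A(r+1).
\end{equation}
Here area is measured by $ds\wedge\lambda+d\lambda$. We use three standard facts.
\begin{enumerate}[label=(H\arabic*)]
\item Two holomorphic curves without a common open piece have isolated
intersections, and each intersection counts positively.
\item Let $J_n\to J$ smoothly. A sequence of $J_n$-holomorphic currents with
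locally bounded area has a subsequence converging to a $J$-holomorphic current,
both as currents and as point sets on compact subsets
\cite[Proposition 3.3]{T}, \cite[Section 5]{H1}.
If the form is fixed and non-degenerate and the actions are at most $A$, then
the limit is asymptotic to periodic orbits and has action at most $A$
\cite[Section 5.3]{H1}.
\item Let $C$ be irreducible and not a trivial cylinder. Consider an end of $C$
at the $q$-fold cover of a simple orbit $\gamma$ with rotation number $\theta$.
Near infinity the end is disjoint from $\R\times\gamma$. Its winding number
$w$ around $\gamma$ satisfies $w\le q\theta$ for a positive end and
$w\ge q\theta$ for a negative end \cite{HWZ1}.
\end{enumerate}

\subsection{Spectral invariants and the Weyl law}

We use the elementary version of the ECH spectrum.

\begin{theorem}[Hutchings {\cite[Theorems 1.14 and 1.19, Sections 3--4]{H2}}]
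\label{thm:weyl}
There are numbers $c_k(Y,\lambda)$, $k\ge1$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<h\le r$, where $h$ is a smooth function and $r$ is a constant,
then $c_k(Y,h\lambda)\le r\,c_k(Y,\lambda)$.
\item $c_k(Y,\lambda)^2/k\to2\int_Y\lambda\wedge d\lambda$ as $k\to\infty$.
\item Let $\lambda$ be non-degenerate and let $J$ be $\lambda$-compatible.
Through any $k$ distinct points of $\R\times Y$ there passes a $J$-holomorphic
current of action at most $c_k(Y,\lambda)$.
\end{enumerate}
\end{theorem}

Property (iii) is the max-min definition of $c_k$, applied to a cylindrical
$J$ after reparametrizing $s$. Property (ii) rests on the Weyl law for ECH
\cite{CGHR}.

\subsection{Chords and periodic orbits}

\begin{theorem}\label{thm:known}
The following hold for every $(Y,\lambda)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every Legendrian knot has a Reeb chord \cite{HT1,HT2}.
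\item There are at least two simple periodic orbits \cite{CH}.
\item If there are exactly two, then both are elliptic with irrational
rotation number \cite[Theorem 1.2]{CHHL}.
\end{enumerate}
\end{theorem}

\section{A nontrivial curve through every point}\label{sec:curves}

The point $x$ in the next lemma is allowed to lie on a periodic orbit.

\begin{lemma}\label{lem:curve}
There is $A>0$ with the following property. Let $h$ be sufficiently
$C^\infty$-close to $1$, let $\lambda'=h\lambda$ be non-degenerate, and let
$J'$ be $\lambda'$-compatible. Then for every $x\in Y$ there is an irreducible
$J'$-holomorphic curve through $(0,x)$ which has action at most $A$ and is
not a trivial cylinder.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:curve}]
We may assume that $h\le2$ and that all periods of $\lambda'$ are at least
some $\delta>0$ independent of $h$. By Theorem~\ref{thm:weyl}(ii), we can fix
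$k$ such that
\begin{equation}\label{eq:choice}
 A:=2c_k(Y,\lambda)<k\delta .
\end{equation}

Let $\Delta$ be a small embedded $J'$-holomorphic disk centered at $(0,x)$ and
transverse to the leaf through this point. For each $j$, choose $k$ distinct
points of $\Delta$ within distance $1/j$ of the center.
Theorem~\ref{thm:weyl} gives a current $\Ccal_j$ of action at most $A$ through
them. By (H2), we may assume that $\Ccal_j$ converges to a current $\Ccal$ of
action at most $A$ which contains $(0,x)$.

Suppose that no nontrivial component of $\Ccal$ contains $(0,x)$. Then near
this point $\Ccal$ is a trivial cylinder with some multiplicity $m$, and
$m\delta\le A$. Shrink $\Delta$ so that its closure meets $\Ccal$ only at the
center. For large $j$, the current $\Ccal_j$ misses $\partial\Delta$, and its
intersection number with $\Delta$ is $m$. By (H1), this number is at least $k$.
Thus $k\delta\le A$, which contradicts \eqref{eq:choice}.
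\end{proof}

\section{A fibration transverse to the flow}\label{sec:fibration}

\begin{proposition}\label{prop:measure}
For every invariant probability measure $\mu$ on $Y$, there are a periodic
link $L$ and a class $y\in H^1(Y\setminus L;\R)$ with $y(\mu)>0$.
\end{proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:measure}]
Let $A$ be as in Lemma~\ref{lem:curve}. Let $Z$ be the union of the periodic
orbits of period at most $A$. This set is compact and invariant. Write
$\mu=\mu'+\mu''$, where $\mu'$ and $\mu''$ are the restrictions to
$Y\setminus Z$ and $Z$. If $\mu'\ne0$, choose $x_0\in\supp\mu'\setminus Z$.
Otherwise choose $x_0\in\supp\mu\subset Z$. The proof has five steps.

\medskip
\noindent\textbf{Step 1. A sequence of cohomology classes.}
Choose a countable set $\Dcal$ of simple periodic orbits such that every simple
periodic orbit is a limit of members of $\Dcal$, with converging periods.
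If $x_0\in Z$, we include its orbit $\gamma_0$ in $\Dcal$.

Choose non-degenerate forms $\lambda_n=h_n\lambda$ with $h_n\to1$ in
$C^\infty$, such that $h_n=1$ and $dh_n=0$ along the first $n$ members of
$\Dcal$. To do so, first adjust the second derivatives of $h_n$ along these
orbits to make them and their iterates non-degenerate. Then apply the usual
transversality argument \cite[Section 6]{HWZ2} with perturbations vanishing
to second order along them. Each member of $\Dcal$ is an orbit of the Reeb
field $R_n$ of $\lambda_n$ for large $n$.

Choose compatible structures $J_n\to J$. Let $C_n$ be a curve through
$(0,x_0)$ given by Lemma~\ref{lem:curve}, and let $\Sigma_n$ be its projection
to $Y$. The number of ends is bounded. After passing to a subsequence, this
number is constant, and the asymptotic orbit of each end converges to a cover
of a simple orbit of $\lambda$. These limits form a periodic link $L\subset Z$.

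For large $n$, the boundary of $\Sigma_n$ lies in an arbitrarily small tubular
neighborhood of $L$. So intersection with $\Sigma_n$ defines a class
$y_n\in H^1(Y\setminus L;\Z)$. Its values on the meridians are the signed
multiplicities of the limit orbits, and we may assume that they do not depend
on $n$. Therefore
\begin{equation}\label{eq:bn}
 y_n=y_1+b_n,\qquad b_n\in H^1(Y;\Z).
\end{equation}

\medskip
\noindent\textbf{Step 2. Periodic orbits.}
We claim that every simple periodic orbit $\gamma$ of $\lambda$ satisfies
\begin{equation}\label{eq:periodic}
 \liminf_{n\to\infty}y_n(\gamma)\ge0,
 \qquad\text{and that}\qquad
 \liminf_{n\to\infty}y_n(\gamma_0)\ge1\quad\text{if }x_0\in Z.
\end{equation}

First let $\gamma\in\Dcal$. For large $n$, let $i_n$ be the number of
intersections of $C_n$ with $\R\times\gamma$, counted with multiplicity.
By (H1), $i_n\ge0$, and $i_n\ge1$ if $\gamma=\gamma_0$.
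If $\gamma\not\subset L$, then $y_n(\gamma)=i_n$ for large $n$.

Suppose that $\gamma\subset L$. Consider the ends $e$ of $C_n$ whose asymptotic
orbits converge to covers of $\gamma$. Let $q_e$ be the degree of the cover.
Let $w_e$ be the winding number of the end around $\gamma$, and let the sign
$\pm$ be the sign of the end. Sliding a longitude $l$ towards $\gamma$ gives
\[
 y_n(l)=i_n-\sum_e\pm w_e,\qquad y_n(\mer)=\sum_e\pm q_e .
\]
By \eqref{eq:binding},
\[
 y_n(\gamma)=i_n+\sum_e\pm(q_e\theta-w_e).
\]
If $e$ is asymptotic to a cover of $\gamma$ itself, then its term is at least
$-o(1)$. This follows from (H3), because the rotation number of $\gamma$ for
$\lambda_n$ tends to $\theta$. Otherwise $w_e$ is the winding number of an
$R_n$-orbit disjoint from $\gamma$. The lifts of $R_n$ to $M_\gamma$ converge
to the lift of $R$. So these orbits subconverge to closed orbits on
$\partial M_\gamma$, and $w_e\to q_e\theta$. This proves \eqref{eq:periodic}
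for $\gamma\in\Dcal$.

Now let simple orbits $\gamma'$ converge to the $q$-fold cover of a simple
orbit $\gamma$. Eventually $[\gamma']=q[\gamma]$ in $H_1(Y)$.
By \eqref{eq:bn} and the continuity of $y_1$,
\begin{equation}\label{eq:uniform}
 y_n(\gamma')-q\,y_n(\gamma)=y_1(\gamma')-q\,y_1(\gamma)\longrightarrow0
 \qquad\text{uniformly in }n.
\end{equation}
Taking $q=1$ and $\gamma'\in\Dcal$, we obtain \eqref{eq:periodic} in general.

\medskip
\noindent\textbf{Step 3. The curves away from $Z$.}
By (H2), any sequence of translates of the $C_n$ subconverges to a
$J$-holomorphic current satisfying \eqref{eq:area}. If this current contains
an open piece of a leaf, then it contains the whole leaf.
Letting $r\to\infty$ in \eqref{eq:area}, we see that the leaf then lies over
$Z$. So over $Y\setminus Z$ the limit meets each leaf in isolated points.
In particular, it has positive $d\lambda$-area near each of its points there.

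Let $K\subset Y\setminus Z$ be compact. It follows that there is $\epsilon>0$
with the following property for large $n$. If $C_n$ meets $[s,s+1]\times K$,
then its $d\lambda_n$-area in $[s-1,s+2]\times Y$ is at least $\epsilon$.
By \eqref{eq:area}, the part of $C_n$ over $K$ therefore lies in a bounded
number of slabs of height one. After passing to a subsequence, we obtain three
conclusions.
\begin{enumerate}[label=(\roman*)]
\item \emph{The restriction of $y_n$ to $Y\setminus Z$ is independent of $n$.}
Indeed, a loop in $Y\setminus Z$ has a Poincar\'e dual form with compact support
in $Y\setminus Z$. The integral of this form over $C_n$ is bounded.
So the integral classes $b_n$ are bounded on the image of $H_1(Y\setminus Z)$
in $H_1(Y)$, which is finitely generated.
\item \emph{Every trajectory in $Y\setminus Z$ has a point with a neighborhood
that is disjoint from $\Sigma_n$ for infinitely many $n$.}
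Let $K$ be a neighborhood of a compact segment of the trajectory. Along a further
subsequence, the part of $C_n$ in each of the above slabs converges after
translation. The limits have finitely many points over the segment. Any other
interior point of the segment has the required property.
\item \emph{If $x_0\notin Z$, then $x_0$ has an open neighborhood $V$ such
that, for large $n$, every $R_n$-trajectory starting in $V$ meets $\Sigma_n$
at a time in $[-1,1]$.}
Indeed, the limit of the $C_n$ has an isolated intersection with the leaf at
$(0,x_0)$. By (H1), this intersection persists for nearby curves and leaves.
\end{enumerate}
If $x_0\in Z$, we put $V=\varnothing$.

\medskip
\noindent\textbf{Step 4. Measures away from $Z$.}
Let $\nu$ be an ergodic probability measure on $Y\setminus Z$. Choose a recurrent
point $x$ at which the ergodic theorem holds for $\eta(R)$, for closed forms
$\eta$ representing the $y_n$, and for the indicator function of $V$.
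By (ii), after moving $x$ along its trajectory, there is a small ball
$B\subset Y\setminus Z$ around $x$ which misses $\Sigma_n$ for infinitely many
$n$. Take $t_j\to\infty$ with $\phi^{t_j}(x)\in B$. Close the trajectory of
length $t_j$ by a segment in $B$ to obtain a loop $\ell_j$.

Fix $j$ and take such an $n$ large. The $R_n$-trajectory of $x$ of length $t_j$,
closed up in $B$, is homotopic to $\ell_j$ in $Y\setminus Z$.
By (H1), all its intersections with $\Sigma_n$ are positive.
By (iii), each time in $[1,t_j-1]$ at which it lies in $V$ is within distance
one of an intersection. Letting $n\to\infty$ and using (i), we get
\[
 y_1(\ell_j)\ge\tfrac12\bigl|\{t\in[0,t_j]:\phi^t(x)\in V\}\bigr|-1 .
\]
Divide by $t_j$ and use (i) again. This gives $y_n(\nu)\ge\nu(V)/2$ for all $n$.
By ergodic decomposition,
\begin{equation}\label{eq:aperiodic}
 y_n(\mu')\ge\mu'(V)/2 .
\end{equation}

\medskip
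\noindent\textbf{Step 5. Conclusion.}
For $x\in Z$, let $\gamma_x$ be its simple orbit and $T_x$ its period. Then
\[
 y_n(\mu'')=\int_Z\frac{y_n(\gamma_x)}{T_x}\,d\mu(x).
\]
The $\gamma_x$ represent finitely many homology classes, and $y_1(\gamma_x)$
is bounded. By \eqref{eq:periodic}, $b_n$ is bounded below on each of these
classes. So the integrands are uniformly bounded below. Fatou's lemma and
\eqref{eq:periodic} give $\liminf y_n(\mu'')\ge0$.

If $\mu'\ne0$, then $\mu'(V)>0$, and \eqref{eq:aperiodic} gives
$y_n(\mu)>0$ for large $n$. If $\mu'=0$, then \eqref{eq:periodic} and
\eqref{eq:uniform} give $\liminf y_n(\gamma_x)\ge1/2$ for all $x\in Z$ near
$x_0$. These points have positive measure. Fatou's lemma again gives
$y_n(\mu)>0$ for large $n$.
\end{proof}

The rest of this section is the classical argument of Schwartzman and Fried
\cite{Sc,F}; see also \cite{Hr}.

\begin{proposition}\label{prop:fibration}
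There is a periodic link $L_*$ such that, for every periodic link
$L\supset L_*$, there is a fibration $M_L\to\R/\Z$ whose fibres are connected
and positively transverse to the flow.
\end{proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:fibration}]
The space of invariant probability measures is compact. By
Proposition~\ref{prop:measure}, there are a link $L_*$ and classes
$y^1,\dots,y^r$ on $Y\setminus L_*$ which do not vanish simultaneously on any
such measure. The image of $\mu\mapsto(y^1(\mu),\dots,y^r(\mu))$ is compact and
convex, and it misses the origin. Hence some linear combination $y$ of these
classes is positive on all invariant probability measures.

Let $L\supset L_*$, and let $\eta$ represent $y$ on $M_L$. The time average of
$\eta(R)$ over $[0,T]$ is everywhere positive for large $T$. Otherwise a limit
of such averages would give an invariant probability measure $\mu$ with
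$y(\mu)\le0$. Replacing $\eta$ by its time average, we get $\eta(R)>0$.
After a small perturbation and a rescaling, $\eta$ represents a primitive
integral class. Integrating it gives the fibration.
\end{proof}

\section{Arcs without periodic points}\label{sec:gaps}

In this section and the next, $\Lambda$ is a Legendrian knot satisfying
\[
 \FP:\quad\text{only finitely many pairs of distinct points of $\Lambda$
 lie on a common trajectory.}
\]

\subsection{Traces and recurrence}

Fix a periodic link $L\supset L_*$. Let $P$ be a fibre of $M_L$, let
$f:P\to P$ be the return map, and let $\sigma$ be the pullback of $\lambda$
to $P$. Then $d\sigma$ is an $f$-invariant area form on $\Int P$ with finite
total area. In particular, $\partial P\ne\varnothing$. The fibre meets every
boundary torus of $M_L$. If $\tau_d$ is the $d$-th return time, then
\begin{equation}\label{eq:exact}
 (f^d)^*\sigma-\sigma=d\tau_d .
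\end{equation}
Thus the integral of $\sigma$ over a closed curve is invariant under $f$.

The infinite cyclic cover of $M_L$ is $P\times\R$, with vertical trajectories.
Given an arc in $\Lambda\setminus L$, lift it to this cover and project it to
$P$. We call the resulting immersion $a$ a \emph{trace} of the arc.
The other traces of the same arc are the maps $f^k\circ a$, $k\in\Z$.
If the arc tends to a point of $L$, then its trace tends to a point of
$\partial P$, since $\Lambda$ is not tangent to $L$.

Let $a,a'$ be traces. Two points $u,u'$ lie on a common trajectory if and only
if $a(u)=f^k(a'(u'))$ for some $k$. If the trajectory is not periodic, then $k$
is unique. Hence \FP\ gives the following.
\begin{equation}\label{eq:disjoint}
 \parbox{0.82\textwidth}{If $a,a'$ are traces of arcs without periodic points,
 then $a$ and $f^k\circ a'$ have disjoint images for all large $|k|$.}
\end{equation}

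\begin{lemma}\label{lem:recurrence}
Let $c\subset\Int P$ be a piecewise smooth simple closed curve, or a properly
embedded line which separates $\Int P$. Then $f^k(c)\cap c\ne\varnothing$ for
infinitely many $k$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:recurrence}]
Otherwise there is an iterate $g$ of $f$ such that the curves $g^j(c)$ are
pairwise disjoint.

Suppose that $c$ separates. Let $D$ be the closure of a side with at most half
of the total area. For some $j\ge1$, the interiors of $D$ and $g^j(D)$ meet.
Their boundaries are disjoint and connected. So one contains the other with
strictly larger area, or they cover $\Int P$. Both are impossible.

Suppose that $c$ is a non-separating closed curve. Then two of the $g^j(c)$ are
isotopic as oriented curves, so they cobound an annulus. Its area is zero by
\eqref{eq:exact}. This is a contradiction.
\end{proof}

The next lemma combines the existence of one chord with the exactness
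\eqref{eq:exact}. This strategy is due to Colin, Hryniewicz and Rechtman
\cite{CHR}.

\begin{lemma}\label{lem:oneperiodic}
Under \FP, the knot $\Lambda$ contains a periodic point.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:oneperiodic}]
Suppose not. Parametrize $\Lambda$ by $\R/\Z$, and let $a:\R\to P$ be a trace
of the universal covering. Then $a(t+1)=f^m(a(t))$ for some $m$.
By \eqref{eq:disjoint} and Lemma~\ref{lem:recurrence}, no finite union of traces
of compact arcs contains a simple closed curve. In particular, $a$ is injective.

By Theorem~\ref{thm:known}(i), there is a chord, and its endpoints are distinct.
So $a(t)=f^k(a(t'))$ for some $k$ and some $t,t'$ with $t-t'\notin\Z$.
The embedded arcs $a([t,t+1])$ and $f^k(a([t',t'+1]))$ then have the same
endpoints.

Suppose that $a(r)=f^k(a(r'))$ with $r-r'\in\Z$. Since there is no periodic
point, $k=m(r-r')$. Then $a(t)=a(t'+r-r')$, which contradicts injectivity.
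So every intersection of the two arcs comes from a pair of distinct points of
$\Lambda$. By \FP, there are finitely many intersections. Hence the union of
the arcs contains a simple closed curve, a contradiction.
\end{proof}

\subsection{Gaps}

A \emph{gap} is an open arc of $\Lambda$ which contains no periodic point and
whose endpoints are periodic. The two endpoints may coincide.

\begin{lemma}\label{lem:gap}
Under \FP, if $\Lambda$ has a gap, then case \textup{(b)} of
Theorem~\ref{thm:general} holds. Moreover, $P$ is an annulus, and every gap
joins the two periodic orbits.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:gap}]
Let $L\supset L_*$ be any periodic link containing the endpoints of the gap.
A trace of the gap is a properly immersed line in $\Int P$.
By \eqref{eq:disjoint} and Lemma~\ref{lem:recurrence}, it is embedded and
non-separating. Infinitely many of its images under $f$ are pairwise disjoint.
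Since $P$ is compact, two of them are parallel with the same orientation.

We thus obtain a power $g$ of $f$ and pairwise disjoint lines $a_j=g^j(a_0)$
such that $a_0$ and $a_1$ cobound a closed strip $B_0\cong\R\times[0,1]$ in
$\Int P$. We may assume that $B_0$ lies to the left of $a_0$ and to the right
of $a_1$. Put $B_j=g^j(B_0)$.

Suppose that $B_0,\dots,B_{n-1}$ have disjoint interiors and form a strip $S_n$
with sides $a_0$ and $a_n$. This holds for $n=1$. The strip $B_n$ is attached
to the outer side of $a_n$. If $B_n$ misses $a_0$, then $B_n\setminus a_n$
misses the frontier of $S_n$, and hence misses $S_n$. In this case the same
statement holds for $n+1$. All the $B_j$ have the same area, so this cannot go
on forever. Thus $a_0\subset\Int B_n$ for some $n$.

Since $a_0$ is non-separating, it joins the two ends of $B_n$. So $a_n$ and
$a_0$ cobound a strip $B'\subset B_n$. As before, the interior of $B'$ misses
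$S_n$. Then $S_n\cup B'$ is an open annulus which is open and closed in
$\Int P$. Hence $P$ is an annulus, and $a_0$ joins its two boundary circles.

It follows that every component of $L$ contains an endpoint of the gap.
We were free to add any periodic orbit to $L$. By Theorem~\ref{thm:known}(ii),
there are exactly two simple periodic orbits, and the gap joins them.
Every component of $\Lambda\setminus L$ is now a gap, and the same applies to it.

Finally, suppose that some chord is not contained in $L$. Then two different
traces $a,a'$ of gaps intersect, and by \FP\ they do so in a finite set.
Start at one boundary circle, follow $a$ to its first point on $a'$, and return
along $a'$ to the same circle. This is a separating line in $\Int P$.
It contradicts \eqref{eq:disjoint} and Lemma~\ref{lem:recurrence}.
\end{proof}

\begin{lemma}\label{lem:parity}
Suppose that $\Lambda$ has no chord with distinct endpoints and that case
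\textup{(b)} holds. Then $H_1(Y;\Z/2\Z)\ne0$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:parity}]
The knot meets each of the two orbits $\gamma_1,\gamma_2$ once. It has two gaps
$G$ and $G'$. Let $L=\gamma_1\cup\gamma_2$. By Lemma~\ref{lem:gap},
$M_L\cong T^2\times[0,1]$. Put $H=H_1(M_L;\Z)\cong\Z^2$. The space of
trajectories in the universal cover of $M_L$ is a strip with an action of $H$.
Orient its two boundary lines in the same direction.

By Theorem~\ref{thm:known}(iii), we can trivialize the normal bundle of
$\gamma_i$ so that the linearized flow is an irrational rotation of constant
speed. So we can identify the $i$-th boundary line with $\R$ in such a way that
$H$ acts by translations through an injective homomorphism $\omega_i:H\to\R$.
The endpoints of $G$ and $G'$ over $\gamma_i$ are antipodal points of one
meridian $\mer_i$. Hence the endpoints of their lifts differ by
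$\omega_i(\mer_i)/2$ modulo $\omega_i(H)$.

The lifts of $G$ and $G'$ project to arcs across the strip. Their interiors are
disjoint, since the gaps have no chords. Their endpoints are distinct, since
$\omega_i$ is injective and $\mer_i\notin2H$. So the arcs occur in the same
order on both boundary lines.

Put both origins at the endpoints of one lift of $G$. Comparing the lifts of
$G$, we see that $\omega_1$ and $\omega_2$ have the same sign on each element
of $H$. After rescaling, they are equal to a single $\omega$. Its image is
dense. Therefore the two endpoints of a lift of $G'$ have the same coordinate.
This gives $\omega(\mer_1-\mer_2)/2\in\omega(H)$, that is,
$\mer_1-\mer_2\in2H$. Consequently
\[
 H_1(Y;\Z/2\Z)=H/\langle2H,\mer_1,\mer_2\rangle\ne0. \qedhere
\]
\end{proof}

\section{A finiteness theorem for lobes}\label{sec:lobes}

We keep \FP\ and fix $L\supset L_*$. Choose a nonempty finite set
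$E\subset\Lambda$ which contains $\Lambda\cap L$ and all points that share a
trajectory with another point of $\Lambda$. Let $W$ be a component of
$\Lambda\setminus E$, and fix a trace $a:W\to\Int P$. The trajectory of a point
$u\in W$ meets $\Lambda$ only in $u$. Thus, for every trace $a'$,
\begin{equation}\label{eq:sameparameter}
 u\in W,\quad a(u)=a'(u')\quad\Longrightarrow\quad u=u'.
\end{equation}

Let $I=[u,v]\subset W$ with $u\ne v$, and let $d\ge1$. Suppose that $f^d$ fixes
$a(u)$ and $a(v)$, but no other point of $a(I)$. We then call $I$ a
\emph{lobe interval}. By \eqref{eq:sameparameter},
\[
 \ell=a(I)\cup f^d(a(I))
\]
is a simple closed curve. We call it a \emph{lobe} over $I$. It is
\emph{essential} if it does not bound a disk in $P$. We will repeatedly use the
following consequence of \eqref{eq:sameparameter}.
\begin{equation}\label{eq:barrier}
 \parbox{0.82\textwidth}{No trace of an arc disjoint from $I$ meets any of the
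 curves $f^k(\ell)$. In particular, if two lobes lie over disjoint intervals,
 then all their images under powers of $f$ are mutually disjoint.}
\end{equation}

\subsection{Lobes which bound disks}

\begin{lemma}\label{lem:disk}
Every lobe interval contains the interval of an essential lobe.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:disk}]
Let $\ell$ be a lobe over $I=[u,v]$, defined by $f^d$. Suppose that all lobes
over subintervals of $I$ bound disks. These disks are unique and lie in
$\Int P$, because $\partial P\ne\varnothing$. By \eqref{eq:exact},
\[
 \kappa:=\tau_d(a(v))-\tau_d(a(u))=\pm\int_\ell\sigma\ne0 .
\]

Fix $k\ge1$. The parameters in $I$ of the fixed points of $f^{dk}$ form a closed
set containing $u$ and $v$. The closures of its complementary intervals are
lobe intervals $I_i$. Let $\ell_i$ be their lobes for $f^{dk}$, and let $D_i$
be the disks they bound. The curves $a$ and $f^{dk}\circ a$ have the same
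derivative at almost every point of the closed set. Therefore
\begin{equation}\label{eq:growth}
 k|\kappa|=\Bigl|\int_I(f^{dk}\circ a)^*\sigma-\int_Ia^*\sigma\Bigr|
 \le\sum_i\area(D_i).
\end{equation}
We show that the right side is at most $5\area(P)$.

By \eqref{eq:barrier}, the image under $a$ of the part of $W$ after $I_i$ lies
either inside or outside $D_i$. Call $\ell_i$ \emph{forward enclosing} in the
first case. Define \emph{backward enclosing} in the same way.

Suppose that $\ell_i$ and $\ell_j$ are forward enclosing, and that $I_j$ comes
after $I_i$ and is disjoint from it. Then $D_j\subset\Int D_i$. Continue the
trace $a$ from the end of $I_j$ along $\Lambda$. By \eqref{eq:barrier}, it stays
in $\Int D_j$ until the parameter returns to $I_j$. In particular, it never
tends to $\partial P$, so it can be continued all the way around $\Lambda$.
On the way it passes through $I_i$, where it equals $f^m\circ a$ for some $m$.
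So $f^m(\ell_i)$ meets $\Int D_j$, and by \eqref{eq:barrier} it lies there.
Then
\[
 f^m(D_i)\subset D_j\subset\Int D_i ,
\]
which is impossible since $f$ preserves area.

Hence the intervals of any two forward enclosing lobes touch, and there are at
most two such lobes. Likewise, at most two lobes are backward enclosing.

Let $\ell_i$ and $\ell_j$ be two of the remaining lobes. They share at most one
point. The connected set $\ell_j\setminus\ell_i$ contains $a(\Int I_j)$, so it
lies outside $D_i$. The same holds with $i$ and $j$ exchanged. Thus $D_i$ and
$D_j$ have disjoint interiors. This proves the bound $5\area(P)$, which
contradicts \eqref{eq:growth} for large $k$.
\end{proof}

\subsection{Essential lobes}

\begin{proposition}\label{prop:lobes}
If $W$ contains infinitely many pairwise disjoint lobe intervals, then case
\textup{(c)} of Theorem~\ref{thm:general} holds.
\end{proposition}

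\begin{proof}[\bf Proof of Proposition~\ref{prop:lobes}]
The endpoints of the intervals lie on different periodic orbits. So it suffices
to construct a continuous map $\chi:Y\to\R/\Z$ of degree one on $\Lambda$.
We do this in four steps.

\medskip
\noindent\textbf{Step 1. A stack of annuli.}
By Lemma~\ref{lem:disk}, we have essential lobes $\ell_1,\ell_2,\dots$ over
disjoint intervals $I_1,I_2,\dots$. We pass to a subsequence and orient
$\Lambda$ so that the intervals occur in this order in $W$. The lobes are
disjoint, so we may also assume that they are all isotopic.

Any two of them cobound a unique annulus, since $P$ is not a torus.
Orient them in parallel and put $s_i=\int_{\ell_i}\sigma$. By Stokes' theorem,
the $s_i$ are distinct, and their order is the order in which the curves are
stacked. After passing to a further subsequence, the $s_i$ are nonzero, have one
sign, and are monotone. For $i<j$, let $Q_{ij}$ be the closed annulus between
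$\ell_i$ and $\ell_j$. Its interior contains $\ell_r$ for $i<r<j$.

We claim that
\begin{equation}\label{eq:levels}
 f^k(\ell_r)\cap Q_{ij}=\varnothing
 \qquad\text{for all }k\in\Z\text{ and all }r\notin[i,j].
\end{equation}
Otherwise $f^k(\ell_r)\subset\Int Q_{ij}$ by \eqref{eq:barrier}. This curve is
essential, so it is a core of the annulus. By Stokes' theorem and
\eqref{eq:exact}, $|s_r|$ lies strictly between $|s_i|$ and $|s_j|$.
This contradicts monotonicity.

By \eqref{eq:levels}, neither of $f^k(Q_{13})$ and $Q_{46}$ meets the boundary
of the other. Since they are connected,
\begin{equation}\label{eq:annuli}
 f^k(Q_{13})\cap Q_{46}=\varnothing\qquad\text{for all }k\in\Z .
\end{equation}

\medskip
\noindent\textbf{Step 2. An invariant open set.}
Choose $d\ge1$ such that $f^d$ fixes a point of $\ell_2$ and a point of $\ell_5$.
By \eqref{eq:barrier}, for all $k$ we have
\[
 f^{dk}(\ell_2)\subset Q_{13},\qquad f^{dk}(\ell_5)\subset Q_{46}.
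\]
These two curves cobound an annulus in $Q_{16}$. By uniqueness, this annulus is
$f^{dk}(Q_{25})$.

Let $K_-$, $K_+$ and $K$ be the compact subsets of $Y\setminus L$ swept out by
$Q_{13}$, $Q_{46}$ and $Q_{16}$ during $d$ returns. Then $K_-$ contains all
trajectories through $\ell_2$, and $K_+$ contains all trajectories through
$\ell_5$. By \eqref{eq:annuli}, $K_-\cap K_+=\varnothing$.

Let $U$ be the union of the trajectories through $\Int Q_{25}$. This is an open
subset of $Y$ contained in $K$. Its frontier lies in $K_-\cup K_+$.
To see this, let $z\in\overline U\setminus(K_-\cup K_+)$, and take a ball around
$z$ which misses $L\cup K_-\cup K_+$. Some lift of the ball to $P\times\R$ has
a projection that meets $\Int Q_{25}$. This projection is connected and misses
$\ell_2\cup\ell_5$. So it lies in $\Int Q_{25}$, and $z\in U$.

\medskip
\noindent\textbf{Step 3. The knot crosses $U$ once.}
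The complement of $I_2\cup I_5$ in $\Lambda$ consists of two open arcs.
Let $W_{\rm in}$ be the one containing $I_3$, and let $W_{\rm out}$ be the one
containing $I_1$. The set $a(W_{\rm in})$ meets $\ell_3$ and misses
$\ell_2\cup\ell_5$. Hence $W_{\rm in}\subset U$.

Suppose that a point of $W_{\rm out}$ lies in $U$. Then some trace of its
component in $W_{\rm out}\setminus L$ meets $\Int Q_{25}$.
By \eqref{eq:barrier}, this trace stays in $\Int Q_{25}$. It cannot tend to
$\partial P$, so the component is all of $W_{\rm out}$. In particular,
$f^k(a(I_1))\subset Q_{25}$ for some $k$. This contradicts \eqref{eq:levels}.
Hence $W_{\rm out}\cap U=\varnothing$.

\medskip
\noindent\textbf{Step 4. The map to the circle.}
Choose a continuous function $\chi_0:Y\to[0,1]$ which is $0$ on $K_-$ and $1$ on
$K_+$. Put $\chi=\chi_0\bmod1$ on $U$, and $\chi=0$ elsewhere. By Step 2, this is
a continuous map $Y\to\R/\Z$. It vanishes on $I_2\cup I_5\cup W_{\rm out}$.
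Along $W_{\rm in}$ it lifts to $\chi_0$, which goes from $0$ to $1$.
Thus $\chi$ has degree one on $\Lambda$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:general}]
The hypothesis is \FP. Suppose that neither (b) nor (c) holds. We first prove
the following claim.

\smallskip
\noindent\emph{Claim.} Let periodic points $u_1,u_2,\dots$ of $\Lambda$ converge
strictly monotonically to $z$. Then there are $j$ and $T>0$ such that $\phi^T$
fixes the arc $[u_j,z]$ pointwise.
\smallskip

After discarding finitely many terms, $[u_1,z)$ lies in one component $W$ of
$\Lambda\setminus E$. Let $a$ be a trace of $W$. By
Proposition~\ref{prop:lobes}, we may also assume that no arc $[u_j,u_{j+1}]$
contains a lobe interval. Then any iterate of $f$ which fixes $a(u_j)$ and
$a(u_{j+1})$ fixes $a([u_j,u_{j+1}])$ pointwise.

Let $g=f^d$ fix $a([u_1,u_2])$ pointwise. We show that it fixes all of
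$a([u_1,z))$. Otherwise there is a last $w\in[u_2,z)$ such that $g$ fixes
$a([u_1,w])$. Some $g^k$ fixes the image of an arc just after $w$.
The derivative $N=Dg(a(w))$ has determinant one and fixes a nonzero vector.
So both its eigenvalues are $1$. In a chart, as $p\to a(w)$,
\[
 g^k(p)-p=\sum_{i=0}^{k-1}\bigl(g^i(g(p))-g^i(p)\bigr)
 =\Bigl(\sum_{i=0}^{k-1}N^i+o(1)\Bigr)\bigl(g(p)-p\bigr),
\]
as in Shub and Sullivan \cite{SS}. The matrix $\sum N^i$ is invertible.
Thus every fixed point of $g^k$ near $a(w)$ is fixed by $g$. This contradicts
the choice of $w$.

By \eqref{eq:exact}, $\tau_d\circ a$ is now equal to a constant $T$ on
$[u_1,z)$. Hence $\phi^T$ fixes $[u_1,z)$, and by continuity it fixes $z$.
This proves the claim.

By the claim, the set of periodic points of $\Lambda$ is closed. It is nonempty
by Lemma~\ref{lem:oneperiodic}. A component of its complement would be a gap,
which Lemma~\ref{lem:gap} excludes. So every point of $\Lambda$ is periodic.

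Apply the claim on both sides of each point. We obtain a cover of $\Lambda$ by
finitely many closed arcs, each fixed pointwise by some $\phi^{T_i}$.
If two of these arcs meet, the corresponding $T_i$ are periods of the same
point, so their ratio is rational. Since $\Lambda$ is connected, the $T_i$ have
a common multiple. Thus (a) holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:general} applies to $\Lambda$. Since $H_1(Y;\Z/2\Z)=0$, we have
$H^1(Y;\Z)=0$. This excludes (c). Lemma~\ref{lem:parity} excludes (b).
Hence (a) holds.
\end{proof}

\begin{proof}[\bf Proof of Corollaries~\ref{cor:nondeg} and \ref{cor:finsler}]
A knot of periodic points meets uncountably many simple periodic orbits.
A non-degenerate form has only finitely many periodic orbits below each period.
So Corollary~\ref{cor:nondeg} follows from Theorem~\ref{thm:main}.

A Finsler geodesic flow is a Reeb flow on the unit cotangent bundle. The fibre
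$\Lambda$ over $q$ is Legendrian. Its chords with distinct endpoints are the
geodesic loops with a corner at $q$. The class $[\Lambda]$ is annihilated by the
Euler characteristic if the surface is orientable, and by $2$ otherwise.
So it is torsion unless the surface is a torus. This excludes (c), and
Corollary~\ref{cor:finsler} follows from Theorem~\ref{thm:general}.
\end{proof}

\end{document}
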